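\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{bigtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\bG}{\mathbf{G}}

\begin{document}

\title{\bf Generation of finite simple groups by two elements of prescribed orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every sufficiently large non-abelian finite simple group is generated by an element of order $r$ and an element of order $s$, for all prime divisors $r,s$ of its order that are not both $2$, apart from the known exceptions among the groups $PSp_4(2^f)$ and $PSp_4(3^f)$. For alternating groups of large degree, and classical groups of large dimension over any field, we prove the same for arbitrary element orders. All bounds are independent of the prescribed orders.
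\end{abstract}

\section{Introduction}

A group is $(a,b)$-generated if it has a generating pair whose members have orders $a$ and $b$. For a non-abelian finite simple group $G$ there are two obvious necessary conditions: $a$ and $b$ must be orders of non-identity elements of $G$, and they cannot both be $2$. We call such a pair \emph{admissible} for $G$. The $(a,b)$-generation problem asks which admissible pairs occur.

The pair $(2,3)$ was settled, up to finitely many groups, by Liebeck and Shalev \cite{LS96} and L\"ubeck and Malle \cite{LM}. King \cite{Ki} showed that every non-abelian finite simple group is $(2,r)$-generated for at least one prime $r$. For fixed primes $r,s$, Liebeck and Shalev \cite{LS02} dealt with classical groups whose rank is large in terms of $r$ and $s$; see \cite{LS03} for related results on a fixed pair of finite subgroups. Gerhardt \cite{Ge} and Burness, Gerhardt and Guralnick \cite{BGG1,BGG2} extended the result on primes to simple groups whose order is large in terms of $r$ and $s$.

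In these results either the pair is fixed while the group grows, or the prime is chosen to suit the group. They leave open the possibility that infinitely many simple groups have exceptional pairs of large primes. We show that this does not happen.

\begin{bigtheorem}
There is an absolute constant $c$ with the following property. Let $G$ be a non-abelian finite simple group with $|G|>c$, and let $r\le s$ be prime divisors of $|G|$ with $s>2$. Then $G$ is $(r,s)$-generated, unless $G=PSp_4(2^f)$ and $(r,s)=(2,3)$, or $G=PSp_4(3^f)$ and $s=3$.
\end{bigtheorem}

The exceptions are genuine \cite{LS96}. In large rank the orders need not be prime, and we obtain a complete solution of the $(a,b)$-generation problem.

\begin{bigtheorem}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$, and let $G$ be $A_n$ or a finite simple classical group with natural module of dimension $n$. Then $G$ is $(a,b)$-generated for every admissible pair $(a,b)$.
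\end{bigtheorem}

If $G=\langle x,y\rangle$ is simple and $x^2=1$, then $G=\langle y,y^x\rangle$. So the groups in Theorem 2 are also generated by two conjugate elements of order $b$, for every element order $b>2$. The alternating case goes back in part to Miller \cite{Mi}, and we deduce it quickly from a theorem of Boccara \cite{Bo}. The main work concerns classical groups.

For groups of Lie type, generating pairs are abundant. Write $P_{a,b}(G)$ for the proportion of generating pairs among all pairs of elements of orders $a$ and $b$.

\begin{bigtheorem}
There is an absolute constant $\delta>0$ such that $P_{a,b}(G)\ge\delta$ whenever $G$ is of Lie type and Theorem 1 or 2 asserts that $G$ is $(a,b)$-generated. If the case $G=PSp_4(q)$, $\max(a,b)=3$ is omitted, then these probabilities tend to $1$ as the size of the field tends to infinity, uniformly in the rank and in $(a,b)$.
\end{bigtheorem}

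We have not computed the constants, and we do not treat composite orders in groups of bounded rank.

We mention some related work in which the prime is allowed to vary. Burness and Guralnick \cite{BG} proved that a simple group is generated by a Sylow $2$-subgroup and a Sylow $r$-subgroup, for any prime divisor $r$ of its order. The $(2,r)$-generated groups $PSL_2(q)$ are determined in \cite{FMMS}. On the other hand, infinitely many simple groups are not \emph{invariably} generated by two elements of prime order \cite{GSW}.

Let us describe the proofs. For $x,y\in G$, the probability that $\langle x,y^g\rangle\ne G$ for a random $g\in G$ is at most
\begin{equation}\label{union}
\sum_M |G:M|\,\frac{|x^G\cap M|}{|x^G|}\,\frac{|y^G\cap M|}{|y^G|},
\end{equation}
where $M$ runs over representatives of the classes of maximal subgroups. Estimates of this kind are the basis of \cite{LS96,Ki}, but they cannot suffice here. Take $G=SL_n(2)$ with $n=2e-1$, let $x$ be an involution, and let the order of $y$ be a primitive prime divisor of $2^e-1$. The fixed space of $x$ has dimension at least $e$, and that of $y$ has dimension $e-1$. The stabilizers of points and hyperplanes then contribute at least $2-o(1)$ to \eqref{union}.

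In Section 3 we show that almost all elements of any given order greater than $2$ have one of two shapes. Either every eigenspace has dimension well below $n/2$, or the element resembles $y$ in this example. In the second case we use a direct argument to avoid small invariant subspaces with probability bounded away from zero (Section 4). All other subgroups make a negligible contribution to \eqref{union} (Sections 4 and 5), and Theorem 2 follows in Section 6. In bounded rank we fix $G,r,s$, enlarge the field until the theorem of \cite{BGG2} applies, and then descend to the original field (Section 7).

\section{Preliminary results}

In Sections 2--5, $G$ is a simple classical group over $\mathbb F_q$, of characteristic $p$. Its natural module $V$ has dimension $n$ over $F=\mathbb F_Q$, where $Q=q^2$ if $G$ is unitary and $Q=q$ otherwise. If $G$ is orthogonal and $n$ is odd, then $q$ is odd. Let $I$ be the isometry group of $V$ (so $I=GL(V)$ in the linear case), and write $\Omega=I'$ and $G=\Omega/Z$. In the linear case, orthogonal decompositions are to be read as direct decompositions. We assume that $n$ exceeds a suitable absolute constant. Implied constants are absolute, and $o(1)$ refers to $n\to\infty$, uniformly in $q$.

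Suppose an invertible linear map $g$ acts on a space $A$. For $\zeta\in\overline F$ and $j\ge1$, consider the number
\[
\dim\ker(g-\zeta)^j-\dim\ker(g-\zeta)^{j-1},
\]
computed over $\overline F$. We call these numbers the \emph{columns} of $g$ on $A$ and denote them by $d_i(A)$, where $i=(\zeta,j)$. They sum to $\dim A$ and are additive on direct sums. For two $\langle g\rangle$-modules we have
\begin{equation}\label{hom}
\dim\Hom_{\langle g\rangle}(A,B)=\sum_i d_i(A)d_i(B).
\end{equation}
Put $\kappa(A)=\sum_i d_i(A)^2$. For $g\in GL(V)$ we write $\kappa(g)$ for $\kappa(V)$, and $d(g)$ for the largest column, which is the largest dimension of an eigenspace. Neither changes when $g$ is multiplied by a scalar, and $\kappa(g)\le n\,d(g)$.

\begin{lemma}\label{exact}
Let $B$ be a $\langle g\rangle$-module, and let $A$ and $C$ be a submodule and the corresponding quotient, in either order. Then $d_i(B)\ge d_i(C)$ for all $i$, and
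\[
\kappa(A)\ge\sum_i\big(d_i(B)-d_i(C)\big)^2 .
\]
\end{lemma}

\begin{proof}
By duality we may take $C=B/A$, and we may assume that $\nu=g-\zeta$ is nilpotent. The differences $d_i(B)-d_i(C)$ are the dimensions of the factors of the filtration $(A\cap\nu^jB)_j$ of $A$. Now $\nu|_A$ lies in the nilradical of the algebra stabilizing this filtration. So its centralizer in that algebra has dimension at least the codimension of the nilradical, which is the stated sum.
\end{proof}

The next lemma collects known facts. See \cite{Wa,LSe} for (i) and (ii), \cite{FG,GLT} for (iii), and \cite[\S4.1]{KL} for (iv). Let $\gamma=1$ in the linear and unitary cases, and $\gamma=\frac12$ otherwise.

\begin{lemma}\label{facts}
\begin{enumerate}
\item[(i)] In every dimension $n$, for $g\in I$ we have $|C_I(g)|=q^{\gamma\kappa(g)+O(n)}$. The centralizer of a similarity $g$ in the corresponding algebraic group has dimension $\gamma\kappa(g)+O(n)$.
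\item[(ii)] For $g\in I$, the space $V$ is an orthogonal sum of $g$-invariant subspaces, each of which is an indecomposable module or the sum of an indecomposable module and its dual (conjugate dual in the unitary case). A given module of bounded dimension carries boundedly many non-degenerate invariant forms, up to equivalence.
\item[(iii)] The group $\Omega$ has at most $q^{O(n)}$ conjugacy classes of elements, and at most $q^{O(n)}$ conjugacy classes of maximal subgroups.
\item[(iv)] Let $k\le n/2$. An $\Omega$-orbit of $k$-spaces has length $Q^{k(n-k)+O(k)}$ if $G$ is linear, or if the spaces are non-degenerate or are non-singular $1$-spaces. If $G$ is not linear, an orbit of totally singular $k$-spaces has length $Q^{k(n-3k/2)+O(k)}$.
\end{enumerate}
\end{lemma}

\section{Elements of given order in classical groups}

Set $D=\frac n2+1$ if $G$ is orthogonal and $n\equiv2\pmod4$, and $D=\lceil\frac n2\rceil$ otherwise.

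\begin{lemma}\label{inv}
The proportion of involutions of $G$ whose preimages $x\in\Omega$ satisfy $d(x)\le D$ is at least $(1+O(1/q))^{-1}$.
\end{lemma}

\begin{proof}
Let $h(d)$ be $2d(n-d)$ in the linear and unitary cases, $(d+1)(n-d)$ in the symplectic case, and $d(n-d)$ in the orthogonal case. By \cite[Table 4.5.1]{GLS} and \cite{AS}, for each $d$ there are boundedly many classes of involutions with $d(x)=d$, each of size $O(q^{h(d)})$. The class given in \cite[Table 5]{Ki} has $d(x)=D$, and its size is at least a constant multiple of $q^{h(D)}$. The result follows because $h$ is strictly decreasing for $d\ge D$.
\end{proof}

\begin{proposition}\label{shape}
There is an absolute constant $\eta\in(0,0.01]$ with the following property. Let $b\ge3$ be an element order of $G$. Apart from a proportion at most $q^{-n}$, every element of order $b$ in $G$ has a preimage $y\in\Omega$ of one of the following types:
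\begin{enumerate}
\item[(A)] $d(y)\le(\frac12-\eta)n$;
\item[(B)] $y$ is semisimple, each eigenvalue other than $1$ has degree at least $\eta n$ over $F$, and $\dim C_V(y)\le n-D$, with strict inequality if $G$ is symplectic.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa_0$ be the least value of $\kappa(y)$ for $y\in\Omega$ with image of order $b$. By Lemma \ref{facts}(i),(iii), those $y$ with $\kappa(y)>\kappa_0+n^{3/2}$ form a proportion at most $q^{-n}$. So assume that $\kappa(y)\le\kappa_0+n^{3/2}$. Then we reach a contradiction whenever we can lower $\kappa(y)$ by a constant multiple of $n^2$ without changing the order of the image. We may also assume that some eigenvalue $\beta$ of $y$ has an eigenspace of dimension greater than $0.49n$.

\medskip\noindent\emph{Step 1: a repeated summand.}
Let $t_j$ be the number of Jordan blocks of size $j$ with eigenvalue $\beta$. From $\sum t_j>0.49n$ and $\sum jt_j\le n$ we get $2t_1+t_2>0.47n$. If $t_1\ge0.1n$, put $j=1$. Otherwise put $j=2$; in this case $t_2>0.27n$, and the second column for $\beta$ exceeds $0.39n$.

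The eigenvalues obtained from $\beta$ by Galois conjugation, and by duality if there is a form, have the same Jordan structure as $\beta$. So there are at most two of them. Hence the summands in Lemma \ref{facts}(ii) involving a $\beta$-block of size $j$ have dimension at most $8$, and they fall into boundedly many isometry types. We conclude that $V$ has an orthogonal summand consisting of at least $\epsilon_0n$ isometric copies of one $\langle y\rangle$-module $N$, where $\epsilon_0>0$ is absolute, and
\begin{equation}\label{high}
\dim N\le8,\qquad d_i(V)>0.39n\ \text{ whenever }d_i(N)\ne0 .
\end{equation}
Put $\epsilon=\min(\epsilon_0/3,1/640)$ and $\eta=\epsilon/24$.

\medskip\noindent\emph{Step 2: the prime divisors of $b$.}
We claim that there is no $w\in SL_k(q)$ with $1\le k\le\epsilon n$, $w^b=1$ and $d(w)\le k/3$. Suppose there is. Taking direct sums, we may assume $k\ge\epsilon n/2$.

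Set one copy of $N$ aside, and write the sum of $2k+2$ other copies as $N\otimes F^{2k+2}$, where the second factor has the standard symmetric or hermitian form. This factor has a non-degenerate subspace $W\oplus W^*$, with $W$ and $W^*$ totally isotropic of dimension $k$. Thus $SL_k(q)$ acts by isometries on $U=N\otimes(W\oplus W^*)$, commuting with $y$. Let it act trivially on the orthogonal complement of $U$. Being perfect, it lies in $\Omega$.

The element $(yw)^b=y^b$ is scalar. On the complement of $U$, the element $yw$ agrees with $y$ and has the same minimal polynomial as $y$ has on $V$. So the image of $yw$ has order $b$.

Let $u=\dim U$, so that $\epsilon n\le u\le n/40$. Triangularizing $y$ on $N$ over $\overline F$ shows that all columns of $yw$ on $U$ are at most $u/3$. Expanding the sum of squares and using \eqref{high}, we find
\[
\kappa(yw)-\kappa(y)\le 2\left(\tfrac13-0.39\right)un+2u^2\le-\tfrac1{20}un .
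\]
This contradiction proves the claim.

If $4\mid b$, a product of two $4$-cycles in $SL_8(q)$ violates the claim. If $p$ is odd and divides $b$, so does a unipotent Jordan block of size $3$. Finally let $r\ne p$ be an odd prime divisor of $b$, and let $e$ be the order of $q$ modulo $r$. For $h\in GL_e(q)$ of order $r$, the element $w=h\oplus h^{-1}\oplus1_e$ has $d(w)\le e$, so $3e>\epsilon n$. Therefore $4\nmid b$, and each odd prime divisor $r$ of $b$ satisfies $r\ne p$ and $e>\epsilon n/3$. In particular $r$ divides neither $|Z|$ nor $|I:\Omega|$.

It follows that $y=y_0y_1$ with $y_0,y_1\in\langle y\rangle$, where the order of $y_0$ is the odd part of $b$, the element $y_1^2$ is scalar, and $y_1$ itself is scalar if $b$ is odd. Write $V=V_0\perp V_1$, where $V_0=C_V(y_0)$ and $V_1=[V,y_0]$. The eigenvalues of $y_0$ on $V_1$ have degree at least $\epsilon n/6=4\eta n$ over $F$. So $\dim V_1\ge4\eta n$, and the columns of $y$ on $V_1$ are bounded. Also, $y$ has no eigenvalue in common on $V_0$ and $V_1$.

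\medskip\noindent\emph{Step 3: $b$ even.}
Here $y$ has at most two non-zero columns on $V_0$, say $d\ge d'\ge0$, and $d+d'\le(1-4\eta)n$. If (A) fails, then $d-d'>2\eta n$. In that case $\beta$ is fixed by Galois conjugation and duality, and $y$ acts as the scalar $\beta$ on an orthogonal summand of dimension at least $d-d'$.

Choose a hyperbolic subspace $W\oplus W^*$ of this summand, with $k=\dim W$ divisible by $4$ and $\eta n/4\le k\le\eta n/2$. Let $w\in SL(W)\le\Omega$ be induced by a fixed-point-free involution of a basis of $W$. As in Step 2, the image of $yw$ has order $b$. The columns $d,d'$ are replaced by $d-k,d'+k$, so $\kappa$ drops by $2k(d-d'-k)$. This is a contradiction, so (A) holds.

\medskip\noindent\emph{Step 4: $b$ odd.}
We may take $y=y_0$. Suppose $V_0$ has an orthogonal summand isometric to $V_1$. Repeating the action of $y$ on that summand gives another element of order $b$ in $I$, and it lies in $\Omega$. This lowers $\kappa$ by at least $(\dim V_1)^2-O(n)$, a contradiction.

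Hence $\dim V_0<\dim V_1$ in the linear, unitary and symplectic cases. In the orthogonal case $\dim V_0\le\dim V_1$, and $\dim V_1$ is even. Thus $\dim V_1\ge D$ in every case, with strict inequality in the symplectic case, and (B) holds.
\end{proof}

In the next two sections we fix $x,y\in\Omega$ satisfying the following hypothesis.
\begin{quote}
$(\dagger)$ The element $y$ is of type (A) or (B). Either $x$ is also of one of these types, or $x$ maps to an involution of $G$ and $d(x)\le D$.
\end{quote}
In all cases $d(x)\le\frac n2+1$ and $d(y)\le\frac n2$. Probabilities refer to a uniformly random $g\in\Omega$, and we put $H=\langle x,y^g\rangle$.

\section{Reducible subgroups}

For $h\in\Omega$ with columns $d_i$, and $0\le u\le n$, define
\[
\Phi_h(u)=\max\Big\{\sum_iu_i(d_i-u_i)\ :\ u_i\in\mathbb R,\ 0\le u_i\le d_i,\ \sum_iu_i=u\Big\}.
\]
The proof of part (ii) below uses a finite analogue of the dimension estimates in \cite[\S1]{Lu}.

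\begin{lemma}\label{count}
Let $h\in\Omega$ and $k\le n/2$.
\begin{enumerate}
\item[(i)] At most $Q^{\Phi_h(k)+O(n)}$ subspaces of dimension $k$ are $h$-invariant.
\item[(ii)] If $G$ is not linear, at most $Q^{\frac23\Phi_h(3k/2)+O(n\log n)}$ of them are totally singular.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) There are at most $Q^{O(n)}$ isomorphism types of submodules $N$ of dimension $k$, and the columns $k_i$ of $N$ satisfy $k_i\le d_i$. The number of submodules isomorphic to $N$ is at most $|\Hom_{\langle h\rangle}(N,V)|/|\operatorname{Aut}_{\langle h\rangle}N|$. By \eqref{hom} and Lemma \ref{facts}(i), this is $Q^{\sum k_i(d_i-k_i)+O(n)}$.

(ii) Let $X$ be the group of $\mathbb F_q$-points of the identity component of the algebraic isometry group. Let $P\le X$ be the stabilizer of a totally singular $k$-space, with Levi factor $L$, and let $R$ denote Harish-Chandra induction from $L$ to $X$.

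If $\psi$ is an irreducible character of $L$, then $R\psi$ is contained in the Harish-Chandra induction of a cuspidal character of some Levi subgroup. So $\langle R\psi,R\psi\rangle$ is at most the order of the Weyl group \cite[Chapters 9, 10]{Ca}. Since $L$ has at most $q^{O(n)}$ classes, $R$ has operator norm at most $q^{O(n\log n)}$ on class functions. If $\theta$ is the characteristic function of a class $l^L$, it follows that
\[
(R\theta)(h)^2\le|C_X(h)|\,\langle R\theta,R\theta\rangle\le q^{O(n\log n)}\,\frac{|C_X(h)|}{|C_L(l)|}.
\]
Now $(R\theta)(h)$ counts the $h$-invariant spaces $W$ in the orbit $X/P$ for which the action of $h$ on $W$ and $V'=W^\perp/W$ is given by $l^L$. By Lemma \ref{facts}(i), their number is at most $Q^{E+O(n\log n)}$, where
\[
E=\tfrac14\big(\kappa(V)-\kappa(V')\big)-\tfrac12\kappa(W).
\]
Put $j_i'=d_i-d_i(V/W)$ and $j_i''=d_i(V/W)-d_i(V')$, and let $j_i=(j_i'+j_i'')/2$. Since $\kappa(V/W^\perp)=\kappa(W)$, Lemma \ref{exact} shows that these numbers are non-negative and that $\kappa(W)$ is at least each of $\sum j_i'^2$ and $\sum j_i''^2$. By convexity $\kappa(W)\ge\sum j_i^2$. As $d_i(V')=d_i-2j_i$ and $\sum j_i=k$, we obtain
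\[
E\le\sum_ij_i\left(d_i-\tfrac32j_i\right)\le\tfrac23\Phi_h(3k/2).
\]
Now sum over the classes of $L$ and the at most two orbits of totally singular $k$-spaces.
\end{proof}

\begin{lemma}\label{phi}
If $k\le n/2$ and $u\in\{k,3k/2\}$, then
\[
\Phi_x(u)+\Phi_y(u)\le u(n-u)-\tfrac12\eta k^2+O(n).
\]
\end{lemma}

\begin{proof}
Write $u_i=t_id_i$. For any $h$, concavity of $t(1-t)$ gives
\[
\sum_iu_i(d_i-u_i)\le d(h)\sum_id_it_i(1-t_i)\le\frac{d(h)}n\,u(n-u).
\]
Thus $\Phi_x(u)\le\frac12u(n-u)+O(n)$. Since $u(n-u)\ge k^2/2$, the same inequality completes the proof if $y$ is of type (A).

If $y$ is of type (B), then one column is at most $n/2$ and the others are bounded. For $u\le n/4$ we get
\[
\Phi_y(u)\le u\left(\tfrac n2-u\right)+O(n)=\tfrac12u(n-u)-\tfrac12u^2+O(n).
\]
For $n/4\le u\le3n/4$ we get $\Phi_y(u)\le n^2/16+O(n)$, while $\frac12u(n-u)\ge3n^2/32$. In both cases we gain at least $k^2/8$.
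\end{proof}

Let $\mathcal E$ be the event that all of the following hold:
\begin{itemize}
\item $H$ has no non-zero invariant subspace of dimension at most $n^{2/3}$ in $V$;
\item if $G$ is linear, the same is true in $V^*$;
\item if $G$ is symplectic and $q$ is even, $H$ fixes no quadratic form polarizing to the form on $V$.
\end{itemize}
The next proof comes down to a transversality question for large eigenspaces. Generation by a different kind of element with large $1$-eigenspace is studied in \cite{GNP}.

\begin{proposition}\label{event}
We have $\Pr(\mathcal E)\ge\frac1{64}$ and $\Pr(\mathcal E)\ge1-O(1/q)$.
\end{proposition}

\begin{proof}
Suppose first that $x$ or $y$ is of type (A), so $d(x)+d(y)\le(1-\eta)n+1$. An invariant subspace of least dimension is of one of the kinds in Lemma \ref{facts}(iv). By \eqref{hom}, an element $h$ has at most $Q^{kd(h)+k^2}$ invariant $k$-spaces. So for $k\le n^{2/3}$, the probability that $H$ fixes a $k$-space of one of these kinds is at most
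\[
Q^{k(d(x)+d(y)-n)+O(k^2)}\le Q^{-\eta kn/2}.
\]
The same holds for $V^*$. In the symplectic case with $q$ even, $h$ fixes at most $q^{d(h)}$ quadratic forms, and both orbits of forms have length at least $q^n/4$. Hence $\Pr(\mathcal E)\ge1-O(q^{-\eta n/2})$.

Now suppose that $y$ is of type (B), and that $x$ is of type (B) or maps to an involution. Put $Y=C_V(y^g)$, so $\dim Y\le n-D$. Every $y^g$-invariant subspace of dimension less than $\eta n$ lies in $Y$. Call a subspace $S$ \emph{transversal} if
\begin{enumerate}
\item[(a)] $S\cap C_V(x)=0$, when $x$ is of type (B);
\item[(b)] $S$ meets each eigenspace of $x$ trivially, when $x^2$ is scalar and the eigenvalues of $x$ lie in $F$;
\item[(c)] $S\cap xS=0$, when $x^2$ is scalar and $F[x]$ is a field of degree $2$ over $F$.
\end{enumerate}
If $Y$ is transversal, then the first condition in $\mathcal E$ holds.

Let $S$ be transversal of dimension $j<n-D$. Then $S+\langle v\rangle$ is transversal provided that $v$ avoids certain subspaces containing $S$. These are $S+C_V(x)$ in case (a), the sums of $S$ with the eigenspaces in case (b), and $S+xS$ in case (c). Each has codimension at least $n-D-j$. There are at most two of them, and only one if $q$ is even.

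Assume that $G$ is not linear. The distribution of $Y$ is unchanged if $g$ is chosen from $I$, since the stabilizer of $Y$ in $I$ supplements $\Omega$. Decompose $C_V(y)$ into non-degenerate orthogonal pieces, of dimension $2$ if the bilinear form is alternating and of dimension $1$ otherwise. Take a basis adapted to this decomposition, and reveal the corresponding basis vectors of $Y$ one at a time.

Suppose that $v_1,\dots,v_j$ have been revealed and span a transversal subspace $S$. Let $S_0\le S$ be the sum of the completed pieces. By Witt's lemma, $v_{j+1}$ is uniformly distributed over the non-zero vectors of prescribed norm in an affine space $A$. Here $A=S_0^\perp$ at the start of a piece, and $A=\{v\in S_0^\perp:(v_j,v)=1\}$ in the middle of one. The norm is the value of the quadratic or hermitian form; there is no such condition in the symplectic case.

Let $B\supseteq S$ be a subspace of codimension $m\le n/10$ in $V$. Since $V=S_0\oplus S_0^\perp$, the intersection $B\cap A$ is empty or has codimension $m$ in $A$. As $\dim S_0^\perp\ge n/2$, the form has rank at least $n/4$ on the direction spaces of $A$ and $B\cap A$. By the usual bound for quadratic Gauss sums, each norm occurs on these affine spaces with frequency $(1+o(1))/q$. Therefore
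\[
\Pr(v_{j+1}\in B)\le(1+o(1))\,Q^{-m}.
\]
A forbidden subspace of larger codimension can be enlarged before applying this bound. Put $m_j=\min(n-D-j,\lfloor n/10\rfloor)$. It follows that transversality is lost at this step with conditional probability at most $0.7\cdot2^{1-m_j}$, and also at most $3Q^{-m_j}$. Since
\[
\prod_{m\ge1}\left(1-0.7\cdot2^{1-m}\right)>0.13,
\]
the space $Y$ is transversal with probability at least $1/8$, and at least $1-O(1/q)$.

In the linear case, reveal dual bases $v_1,\varphi_1,v_2,\varphi_2,\dots$ of $C_V(y^g)$ and $C_{V^*}(y^g)$ alternately. The vector $v_{j+1}$ is a uniform non-zero element of $\bigcap_{i\le j}\ker\varphi_i$, which is a complement to $S$. The functional $\varphi_{j+1}$ is uniform subject to $\varphi_{j+1}(v_{j+1})=1$ in the annihilator of $S$, which is a complement to $\langle\varphi_1,\dots,\varphi_j\rangle$. The same bounds therefore apply at every step. Both fixed spaces are transversal with probability at least $1/64$, and at least $1-O(1/q)$.

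Finally let $G$ be symplectic with $q$ even, and condition on a transversal $Y$. Since $\dim[V,x]\ge n/2$ and $\dim Y<n/2$, we can choose $0\ne w\in[V,x]\cap Y^\perp$. An $x$-invariant quadratic form $\mathsf Q$ satisfies $\mathsf Q(v+xv)=(v,xv)$, so all such forms take the same value at $w$. Likewise all $y^g$-invariant forms have the same restriction $\mathsf Q_g$ to $[V,y^g]=Y^\perp$.

The conditional distribution of $y^g$ is invariant under conjugation by $Sp(Y^\perp)$. So $\mathsf Q_g(w)$ is distributed as the value of a fixed non-degenerate quadratic form at a random non-zero vector of $Y^\perp$. Hence $H$ fixes a quadratic form with conditional probability at most $(1+o(1))/q$. This gives both bounds.
\end{proof}

\begin{proposition}\label{red}
The probability that $\mathcal E$ holds and $H$ is reducible is at most $q^{-n}$.
\end{proposition}

\begin{proof}
In this event $H$ fixes a $k$-space of one of the kinds in Lemma \ref{facts}(iv), with $n^{2/3}<k\le n/2$. In the linear case this space may lie in $V^*$. Put $(u,\lambda)=(3k/2,2/3)$ for a totally singular space when $G$ is not linear, and $(u,\lambda)=(k,1)$ otherwise. By Lemmas \ref{facts}(iv), \ref{count} and \ref{phi}, a given orbit of subspaces contributes at most
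\[
Q^{\lambda(\Phi_x(u)+\Phi_y(u)-u(n-u))+O(n\log n)}\le Q^{-\eta n^{4/3}/3+O(n\log n)} .
\]
There are $O(n)$ orbits to consider.
\end{proof}

\section{Irreducible maximal subgroups}

Let $\mathcal M$ be the set of irreducible maximal subgroups of $\Omega$, omitting the subgroups $O^\pm_n(q)$ of $Sp_n(q)$ when $q$ is even. For elements of prime order, bounds on the intersection of a class with such a subgroup are given in \cite{LS99,Bu}. We need a version for arbitrary elements, but can tolerate a larger error term.

\begin{lemma}\label{large}
Let $M\in\mathcal M$ with $|M|>|\Omega|^{\eta/4}$. Then there is $\theta\le\frac12$ such that $|M|=|\Omega|^\theta q^{O(n)}$ and
\[
|h^\Omega\cap M|\le|h^\Omega|^\theta q^{O(n)}\qquad\text{for all }h\in\Omega .
\]
\end{lemma}

\begin{proof}
We use Aschbacher's theorem \cite{As}, in the notation of \cite{KL}. Subgroups in $\mathscr C_6$, $\mathscr C_7$ and $\mathscr S$ have order at most $q^{O(n\log n)}$, by \cite[Chapter 4]{KL} and \cite{Li}. So $M$ lies in $\mathscr C_2$, $\mathscr C_3$, $\mathscr C_4$, $\mathscr C_5$ or $\mathscr C_8$. The lower bound on $|M|$ also bounds the number of summands, the degree of the field extension, or the dimension of the smaller tensor factor, as appropriate. In particular $M$ has $k(M)\le q^{O(n)}$ classes.

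It is therefore enough to find $\theta\le\frac12$ such that $|M|=|\Omega|^\theta q^{O(n)}$ and
\begin{equation}\label{cent}
|C_M(h)|\ge q^{\theta\gamma\kappa(h)-O(n)}\qquad\text{for all }h\in M .
\end{equation}
We use Lemma \ref{facts}(i), and the fact that a linear algebraic group over $\mathbb F_q$ of dimension $m$ and rank $O(n)$ has at least $q^{m-O(n)}$ rational points.

If $M\in\mathscr C_5\cup\mathscr C_8$, then up to scalars and index $q^{O(1)}$, $M$ is a classical group of dimension $n$. Here \eqref{cent} is immediate, with $\theta=1/t$ for a subfield subgroup of the same type and field index $t$, and $\theta=\frac12$ otherwise.

Suppose $M\in\mathscr C_4$ preserves $V=V_1\otimes V_2$, with $t=\dim V_1\ge2$ bounded. Put $\theta=1/t^2$ and write $h=h_1\otimes h_2$. Over $\overline F$, the module $V$ has a filtration with $t$ factors on which $h$ acts as scalar multiples of $h_2$. The dimension of $\Hom$ is subadditive in each variable, so \eqref{hom} and the Cauchy--Schwarz inequality give $\kappa(h)\le t^2\kappa(h_2)$. This proves \eqref{cent}.

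If $M\in\mathscr C_2\cup\mathscr C_3$, then over $\overline F$ it preserves a decomposition of $V$ into $t$ subspaces of equal dimension. Put $\theta=1/t$. Up to index $q^{O(1)}$, $M$ is the group of rational points of the stabilizer $\mathbf M$ of this decomposition in $GL_n$, $Sp_n$ or $O_n$. There are two possibilities.

In the first, $\mathbf M^\circ$ is a product of $t$ classical groups of dimension $n/t$, of the same kind as the ambient group. Let $h$ permute the summands in cycles of lengths $\ell_j$, and let $\kappa_j$ be the value of $\kappa$ for $h^{\ell_j}$ on a summand in the $j$th cycle. Then $\dim C_{\mathbf M}(h)=\gamma\sum\kappa_j+O(n)$. The span of the $j$th cycle is an induced module, so it has $\kappa=\ell_j\kappa_j$ by Frobenius reciprocity. Since columns are additive,
\[
\kappa(h)\le\Big(\sum_j\sqrt{\ell_j\kappa_j}\Big)^2\le t\sum_j\kappa_j ,
\]
and \eqref{cent} follows.

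In the second, $\gamma=\frac12$, $t=2$, the summands are totally singular, and $\mathbf M^\circ=GL_{n/2}$. Define $\kappa_1$ as before. If $h$ fixes both summands, then $\dim C_{\mathbf M}(h)=\kappa_1\ge\kappa(h)/4$, as required. If $h$ interchanges them, then $\kappa(h)=2\kappa_1$ and $|C_M(h^2)|\ge q^{\kappa_1-O(n)}$. By the Frobenius--Schur formula, the number of square roots of $h^2$ in $M$ is at most
\[
\sum_{\chi\in\operatorname{Irr}M}|\chi(h^2)|\le\big(k(M)\,|C_M(h^2)|\big)^{1/2}.
\]
These roots include the $C_M(h^2)$-conjugates of $h$. Hence $|C_M(h)|\ge(|C_M(h^2)|/k(M))^{1/2}$, which gives \eqref{cent}.
\end{proof}

\begin{proposition}\label{irr}
The probability that $H$ lies in a member of $\mathcal M$ is at most $q^{-n}$.
\end{proposition}

\begin{proof}
By $(\dagger)$ we have $\kappa(x)\le n^2/2+n$. Also $\kappa(y)\le(\frac12-\eta)n^2$; in type (B) this holds because $\kappa(y)\le n^2/4+O(n)$. So Lemma \ref{facts}(i) gives
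\[
|x^\Omega|\,|y^\Omega|\ge|\Omega|^{1+\eta/2}.
\]
Consider the term of \eqref{union}, for the group $\Omega$, belonging to $M\in\mathcal M$. If $|M|\le|\Omega|^{\eta/4}$, it is at most $|M||\Omega|^{-\eta/2}\le|\Omega|^{-\eta/4}$. Otherwise, by Lemma \ref{large}, it is at most
\[
\left(\frac{|\Omega|}{|x^\Omega||y^\Omega|}\right)^{1-\theta}q^{O(n)}\le|\Omega|^{-\eta/4}q^{O(n)} .
\]
By Lemma \ref{facts}(iii) there are at most $q^{O(n)}$ terms.
\end{proof}

\section{Proof of Theorem 2}

\begin{proposition}\label{classical}
There are absolute constants $n_0$ and $\delta>0$ such that, for every simple classical group $G$ of dimension $n\ge n_0$ over $\mathbb F_q$ and every admissible pair $(a,b)$,
\[
P_{a,b}(G)\ge\delta\qquad\text{and}\qquad P_{a,b}(G)\ge1-O(1/q).
\]
\end{proposition}

\begin{proof}
We may assume $b\ge3$. By Lemma \ref{inv} and Proposition \ref{shape}, random elements of orders $a$ and $b$ have preimages satisfying $(\dagger)$ with probability at least $(1+O(1/q))^{-1}$. Condition on their conjugacy classes. If $\mathcal E$ holds and $H\ne\Omega$, then $H$ is reducible or lies in a member of $\mathcal M$. Hence $\Pr(H=\Omega)\ge\Pr(\mathcal E)-2q^{-n}$ by Propositions \ref{red} and \ref{irr}. Now apply Proposition \ref{event}.
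\end{proof}

It remains to deal with $A_n$. For $x\in S_n$, let $v(x)$ be $n$ minus the number of cycles of $x$, counting fixed points as cycles.

\begin{lemma}\label{perm}
Let $n$ be large and $a\ge3$, and suppose $x$ maximizes $v$ among the elements of order $a$ in $A_n$. Then either $v(x)\ge0.51n$, or $x$ is a cycle of prime length $\ell$ with $n/2<\ell\le n-3$.
\end{lemma}

\begin{proof}
Suppose $v(x)<0.51n$. Let $x$ have $f$ fixed points and $t$ cycles of length $2$. Counting cycles gives $f+t+(n-f-2t)/3>0.49n$, that is, $2f+t>0.47n$.

If $a$ is even, then $f\le3$, since otherwise we could add two transpositions. So $t>0.47n-6$, and $x$ has a cycle of length $k$ with $3\le k<0.06n+12$. Replace $2k$ of the transpositions by four $k$-cycles. This preserves order and parity and increases $v$, a contradiction.

So $a$ is odd, $t=0$ and $f>0.23n$. By maximality, every prime divisor of $a$ exceeds $f$. Hence $x$ has at most four non-trivial cycles, each of prime length greater than $f$. If there were two or more, we would have $f<n/3$ and $v(x)\ge2n/3-4$. So $x$ is a single cycle of prime length $\ell>n/2$, and $\ell=v(x)+1\le n-3$.
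\end{proof}

We use the following part of Boccara's theorem \cite{Bo}. Let $x,y\in S_n$ and $2\le\ell\le n$, and suppose that $v(x)+v(y)+\ell-1$ is even and at least $2n$. Then there are conjugates of $x$ and $y$ which generate a transitive group and whose product is an $\ell$-cycle.

\begin{proposition}\label{alt}
For $n$ sufficiently large, $A_n$ is $(a,b)$-generated for every admissible pair $(a,b)$.
\end{proposition}

\begin{proof}
A transitive group containing a cycle of prime length $\ell$ with $n/2<\ell\le n-3$ is primitive, and so contains $A_n$ by Jordan's theorem.

Choose $x,y\in A_n$ of orders $a$ and $b\ge3$, each maximizing $v$. Then $v(x)\ge2\lfloor n/4\rfloor$; this is clear for $a=2$, and follows from Lemma \ref{perm} otherwise. If $v(y)\ge0.51n$, choose a prime $\ell$ with $0.995n<\ell\le n-3$, and apply Boccara's theorem.

Otherwise $y$ is an $\ell$-cycle as in Lemma \ref{perm}. Since $\ell$ is odd and $\ell>n/2$, checking the residues of $n$ modulo $4$ gives $\ell\ge n-2\lfloor n/4\rfloor$. So $x$ has at most $\ell$ cycles, and some conjugate of $y$ has support meeting all of them. This conjugate generates a transitive group with $x$.
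\end{proof}

Propositions \ref{classical} and \ref{alt} prove Theorem 2.

\section{Proof of Theorems 1 and 3}

In view of Section 6, only groups of Lie type of bounded rank remain. Let $\bG$ be a simple adjoint algebraic group over $\overline{\mathbb F}_p$, and let $\sigma$ be a Steinberg endomorphism such that $G=O^{p'}(\bG^\sigma)$ is simple. Let $q$ be the absolute value of the eigenvalues of $\sigma$ on the character group of a $\sigma$-stable maximal torus. Then $|G|$ lies between constant multiples of $q^{\dim\bG}$. Put $G_f=O^{p'}(\bG^{\sigma^f})$. In this section, implied constants depend only on the rank.

We quote \cite[Theorem 16]{BGG2}.

\begin{theorem}\label{bgg}
Fix primes $r\le s$ with $s>2$. Let $S$ run through the non-abelian finite simple groups of order divisible by $r$ and $s$, omitting the $4$-dimensional symplectic groups if $s=3$. Then $P_{r,s}(S)\to1$ as $|S|\to\infty$.
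\end{theorem}

We also need two results of Larsen and Pink \cite[Theorems 0.5 and 4.2]{LP}, both uniform in $p$.
\begin{enumerate}
\item[(LP1)] There is a representation of $\bG$, defined over $\mathbb Z$ and depending only on the root system, with the following property. Call a finite subgroup $H$ \emph{general} if it has the same invariant subspaces as $\bG$. For every general $H$ there is a Steinberg endomorphism $\tau$ such that $(\bG^\tau)'$ is simple and $(\bG^\tau)'\le H\le\bG^\tau$.
\item[(LP2)] If $X$ belongs to a fixed constructible family of proper subvarieties of $\bG$, then $|X\cap\bG^\sigma|=O(q^{\dim\bG-1})$.
\end{enumerate}

The following descent principle is related to the zero-one laws of \cite{GLLS}. What matters here is that the bound depends neither on the characteristic nor on the elements.

\begin{proposition}\label{descent}
Let $x,y\in G$. Suppose that for infinitely many $f$, at least half of the elements $g\in G_f$ satisfy $\langle x,y^g\rangle=G_f$. Then the proportion of $g\in G$ with $\langle x,y^g\rangle\ne G$ is $O(q^{-1/2}\log q)$.
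\end{proposition}

\begin{proof}
Let $B$ be the set of $g\in\bG$ such that, in the representation of (LP1), $x$ and $y^g$ fix a subspace which is not $\bG$-invariant. As $p,x,y$ vary, these sets form a constructible family. So do the stabilizers of the subspaces that are not $\bG$-invariant, and hence $G_f$ is general for large $f$ by (LP2).

If $B$ were dense, its complement would lie in a proper subvariety. By (LP2), the proportion of $g\in G_f$ with $\langle x,y^g\rangle=G_f$ would then tend to $0$, contrary to hypothesis. So $B$ is not dense. By (LP2) again, $\langle x,y^g\rangle$ is general for all but a proportion $O(1/q)$ of the elements $g\in G$.

By \cite[Lemma 2.5.7]{GLS}, a bijective endomorphism of $\bG$ which centralizes a simple group $(\bG^\tau)'$ is a power of $\tau$. In particular, general subgroups have trivial centralizer in $\bG$. The generating pairs for the groups $G_f$ therefore give infinitely many orbits of dimension $\dim\bG$ on the irreducible variety $x^\bG\times y^\bG$. Hence
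\[
\Delta:=\dim x^\bG+\dim y^\bG-\dim\bG\ge1 .
\]

It remains to count the pairs in $x^G\times y^G$ which generate a general proper subgroup of $G$. For such a pair, with $\tau$ as in (LP1), we have $\sigma=\tau^k$ for some $k$ with $2\le k\le2\log_2q$. By the Lang--Steinberg theorem, for each $k$ there are $O(1)$ possibilities for $\tau$ up to $\bG$-conjugacy.

Fix one of them. The group $\bG^\tau$ contains $O(q^{(\dim\bG+\Delta)/k})$ pairs from $x^\bG\times y^\bG$, and acts freely on those which generate general subgroups. These pairs thus lie in $O(q^{\Delta/k})$ orbits of $\bG$. Since the stabilizers are trivial, each such orbit contains at most $|\bG^\sigma|$ pairs fixed by $\sigma$. As $|x^G||y^G|$ is at least a constant multiple of $q^{\dim\bG+\Delta}$, the proportion we are counting is
\[
\sum_kO\big(q^{-\Delta(1-1/k)}\big)=O(q^{-1/2}\log q).\qedhere
\]
\end{proof}

Call an element $x\in G$ of prime order $r$ \emph{maximal} if $\dim x^\bG$ is as large as possible among the elements of order $r$ in $G$.

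\begin{lemma}\label{top}
All but a proportion $O(1/q)$ of the elements of order $r$ in $G$ are maximal.
\end{lemma}

\begin{proof}
The size of $x^G$ lies between constant multiples of $q^{\dim x^\bG}$, and each $\bG$-class contains $O(1)$ classes of $G$. So it suffices to show that, among the $\bG$-classes of elements of order $r$ meeting $G$, the proportion of maximal ones is bounded away from zero.

If $r=p$ or $r$ is bounded, there are only $O(1)$ such classes. Otherwise a Sylow $r$-subgroup of $G$ lies in a maximal torus. Let $A$ be its subgroup of elements of order dividing $r$. Each class in question meets $A$, and does so in $O(1)$ elements. An element of $A$ is maximal if it avoids the kernel of every root that is non-trivial on $A$. This excludes a proportion $O(1/r)$ of $A$.
\end{proof}

\begin{proposition}\label{bounded}
Let $r\le s$ be prime divisors of $|G|$ with $s>2$. If $s=3$, assume that $G$ is not a $4$-dimensional symplectic group. Then $P_{r,s}(G)\ge1-O(q^{-1/2}\log q)$, where the implied constant is independent of $r$ and $s$.
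\end{proposition}

\begin{proof}
Fix $G,r,s$, and let $f$ run through the positive integers congruent to $1$ modulo a sufficiently divisible integer depending on $G$. Then $G_f$ has the same type as $G$. By the order formulae, $|G_f:G|$ is coprime to each prime divisor of $|G|$ other than $p$. Also $\sigma^f$ and $\sigma$ induce the same permutation of the finitely many unipotent classes of $\bG$. By the theorems of Sylow and Lang--Steinberg, every element of order $r$ or $s$ in $G_f$ is therefore $\bG$-conjugate to an element of $G$.

Let $x,y\in G$ be maximal, of orders $r$ and $s$. The elements of these orders in $G_f$ lie in a fixed finite set of $\bG$-classes, among which $x^\bG$ and $y^\bG$ have the largest dimensions for their orders. Hence $x^{G_f}\times y^{G_f}$ contains a proportion of all pairs of elements of orders $r$ and $s$ that is bounded away from zero as $f\to\infty$.

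By Theorem \ref{bgg} we have $P_{r,s}(G_f)\to1$, so $x$ and $y$ satisfy the hypothesis of Proposition \ref{descent}. How large $f$ must be depends on $G,r,s$, but the conclusion of that proposition does not. The result now follows from Lemma \ref{top}.
\end{proof}

The case left out of Proposition \ref{bounded} was settled by Liebeck and Shalev \cite{LS96}; see also \cite{BGG2}. As $q\to\infty$, the probability $P_{2,3}(PSp_4(q))$ is bounded away from zero for $p\ge5$, and $P_{3,3}(PSp_4(q))$ is bounded away from zero for $p\ne3$. In the other characteristics these probabilities are zero.

Finally, a sufficiently large non-abelian simple group is alternating or classical with $n\ge n_0$, or is of Lie type with bounded rank and $q$ large. Theorems 1 and 3 thus follow from Propositions \ref{classical}, \ref{alt} and \ref{bounded} and the previous paragraph. \qed

\end{document}
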